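\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\nm}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}

\title{\textbf{Generalized braids and the $L^p$-metric on the group of area-preserving diffeomorphisms of $T^2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $1<p\leq 2$, and in particular for the kinetic energy metric, the $L^p$-distance on the group of area-preserving diffeomorphisms of the two-torus agrees, up to a multiplicative constant, with the least length of a generalized braid in the sense of Shnirelman. Every generalized braid that has a velocity field, however irregular, is a strong limit of smooth flows with the same endpoints. This is a two-dimensional counterpart of Shnirelman's approximation theorem, and a converse to the known lower bounds by braids. It follows that isotopies of homeomorphisms give no shortcuts, and that the $L^p$-norm is $C^0$-lower semicontinuous up to a constant. The proof inflates randomly chosen strands by the heat flow. In the critical case $p=2$ it rests on a square-integrability estimate for the winding of two strands.
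\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

According to Arnol'd \cite{Ar}, an ideal incompressible fluid moves along geodesics of the right-invariant $L^2$-metric on the group of volume-preserving diffeomorphisms. The distance between two configurations is an infimum over smooth flows, and a minimizing sequence need not converge to a smooth flow. Brenier \cite{Br} relaxed the problem to \emph{generalized flows}, which are incompressible probability measures on the space of particle paths. For the cube of dimension at least three, Shnirelman \cite{Sh94} proved that nothing is lost: a generalized flow with a smooth endpoint is approximated, together with its action, by smooth flows with that endpoint (see also \cite{AF}). Thus the relaxed problem computes the distance.

This fails on surfaces. On the torus Brenier's minimum is bounded independently of the endpoint. On the other hand, the $L^p$-diameter of the group is infinite for every compact oriented surface and every $p\geq1$. This goes back to Eliashberg and Ratiu \cite{ER}, and the last case, the sphere, was settled by Brandenbursky and Shelukhin \cite{BS}.

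The trajectories of a two-dimensional flow are braided, and braiding costs length. Following Gambaudo and Lagrange \cite{GL}, it was shown in \cite[Theorem 1]{BS} that the average word length of the braid traced by a fixed number of points is controlled by the $L^1$-length of the flow. Brandenbursky, Marcinkowski and Shelukhin \cite{BMS} extended this to all orientable surfaces, and further lower bounds are derived from it in \cite{B}. These results leave open the converse question: \emph{are braids the only obstruction to a short flow?}

Shnirelman \cite{Sh99} proposed a relaxation that makes the question precise. A \emph{generalized braid} is a generalized flow in which almost every finite set of paths has the prescribed braid type. Minimizers exist in this class. But a generalized braid is not defined as a limit of smooth flows, and a priori it could be far shorter than every smooth flow with the same endpoints.

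We prove that on the flat torus, for $1<p\leq2$, this does not happen. A generalized braid can be replaced by a smooth flow with the same endpoints, at the cost of a factor depending only on $p$. If the generalized braid has a velocity field, there is no loss at all. Thus finite braids determine the $L^p$-metric up to bi-Lipschitz equivalence.

Our method is to sample $N$ strands and to inflate them to cells that fill all of the torus except a set of tiny area. Homotopic braids then give diffeomorphisms that differ by an isotopy supported in that set. The inflation is the heat-flow transport of Otto and Villani \cite{OV} and of Kim and Milman \cite{KM}, applied to a random point measure. Heat smoothing of such measures is familiar from the matching problem \cite{AST}. The case $p=2$ is critical, because close encounters of two strands make the kinetic energy of the inflated flow diverge logarithmically. We remove the divergence by slowing down the rotation of close pairs. The estimate that permits this is in the spirit of the square sums of Jones \cite{Jo}.

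\textbf{Comparison with \cite{Sh04} and \cite{SZ}}

In the abstract \cite{Sh04} Shnirelman announced that action-minimizing generalized braids have a velocity field. We know of no published proof, and we do not use this statement. If it holds on the torus, then Corollary \ref{cor:min} below shows that his minimum is exactly the $L^2$-distance. Without it we obtain equality only up to a constant. Schiffer and Zizza \cite{SZ} construct short two-dimensional flows in a different class, in which trajectories may intersect and the braid type is not preserved. We make no claim about $p=1$, about $p>2$, or about other surfaces.

\subsection{Preliminaries}

Throughout, $1<p\leq2$. The letters $c,C$ denote positive constants that may change from line to line, also when they appear as exponents. Unless stated otherwise they depend only on $p$ and on the order of the moment being estimated.

\subsubsection{The $L^p$-metric}

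Let $T^2=\R^2/\Z^2$, with Lebesgue measure $\mu$, and let $\G$ be the identity component of its group of area-preserving diffeomorphisms. An isotopy in $\G$ generated by the vector field $u_t$ has length $l_p=\int_0^1\|u_t\|_p\,dt$. The infimum of the lengths of isotopies from $\phi$ to $\psi$ is the right-invariant metric $d_p(\phi,\psi)$.

We allow generating fields in $L^1([0,1],C^\infty)$. Such an isotopy is approximated by smooth ones with the same endpoints, the fields converging in $L^1([0,1],L^p)$. If $\{\phi_t\}$ and $\{\psi_t\}$ start at $\id$ and are generated by $u_t$ and $U_t$, with $\{\phi_t\}$ smooth, then
\begin{equation}\label{eq:compare}
d_p(\phi_1,\psi_1)\leq C_\phi\int_0^1\|U_t-u_t\|_p\,dt,
\end{equation}
where $C_\phi$ depends only on $\{\phi_t\}$. To see this, consider the path $\phi_1\phi_t^{-1}\psi_t$, which is generated by $(\phi_1\phi_t^{-1})_*(U_t-u_t)$.

\subsubsection{Braids and generalized braids}

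Let $X_N$ be the space of $N$-tuples of distinct points of $T^2$. A \emph{braid} is an absolutely continuous path $\mathbf c=(\gamma_1,\dots,\gamma_N)$ in $X_N$. Its length is
\[l_p(\mathbf c)=\int_0^1\Big(\frac1N\sum_i|\dot\gamma_i(t)|^p\Big)^{1/p}dt.\]
It \emph{follows} an isotopy $\{\phi_t\}$ starting at $\id$ if it is homotopic in $X_N$, with fixed endpoints, to $t\mapsto(\phi_t\gamma_1(0),\dots,\phi_t\gamma_N(0))$.

A \emph{generalized flow} is a probability measure $\Pi$ on $C([0,1],T^2)$ with the following properties: it is concentrated on absolutely continuous paths, $\gamma(t)$ has law $\mu$ for every $t$, and the action $\int\!\int_0^1|\dot\gamma|^p\,dt\,d\Pi$ is finite. Its length and its mean velocity are
\[l_p(\Pi)=\int_0^1\|\dot\gamma(t)\|_{L^p(\Pi)}\,dt,\qquad \bar u_t(x)=\E\,[\dot\gamma(t)\mid\gamma(t)=x].\]
Differentiating $\E f(\gamma(t))$ shows that $\bar u_t$ is weakly divergence-free for almost every $t$. We say that $\Pi$ \emph{has a velocity field} if $\dot\gamma(t)=\bar u_t(\gamma(t))$ for almost every $(t,\gamma)$.

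Following \cite{Sh99}, we call $\Pi$ a \emph{generalized braid for} $\phi\in\G$ if there is a smooth isotopy in $\G$ from $\id$ to $\phi$ such that, for every $N$, almost every $N$-tuple of independent paths with law $\Pi$ is a braid that follows this isotopy. The trajectories of a smooth isotopy form an example.

\subsubsection{The heat-flow transport}

Fix $N\geq1000$ and put $\eps=N^{-1/2}$. We identify $T^2$ by a dilation with $\T=\R^2/(\sqrt N\Z)^2$, on which $N$ points have unit density. We dilate time by the same factor. Then velocities and normalized $L^p$-norms are unchanged, and angular velocities are multiplied by $\eps$. A configuration $x\in X_N$ lifts to a periodic family $(x_a)_{a\in A}$ in $\R^2=\C$, where $A=\{1,\dots,N\}\times\Z^2$. We write $1$ for the index $(1,0)$, and use $0$ as an extra index.

Let $g_s(y)=(2\pi s)^{-1}e^{-|y|^2/2s}$. For small $\sigma>0$ put $\eta=\exp(-\sigma^{-1/4})$. For $s\geq\sigma$ define
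\[m_a=(1-\eta)\,g_s(\cdot-x_a)\ \ (a\in A),\qquad m_0=\eta,\qquad \rho_s=\sum_{a\in A\cup\{0\}}m_a,\qquad w_a=\frac{m_a}{\rho_s},\]
\[W_s=-\tfrac12\nabla\log\rho_s=\sum_aw_aW_a,\qquad W_a=\frac{y-x_a}{2s},\qquad W_0=0.\]
Then $\partial_s\rho+\dv(\rho W)=0$. Hence the flow $\Phi_s$ of $W_s$, started at time $\sigma$, takes $\rho_\sigma dy$ to $\rho_sdy$. Since $\nabla w_a=-2w_a(W_a-W)$, the symmetric matrix $\nabla W$ satisfies
\begin{equation}\label{eq:harnack}
\nabla W=\sum_aw_a\nabla W_a-2\sum_aw_a(W_a-W)^{\otimes2}\leq\frac1{2s}.
\end{equation}
For $s\geq N$ we have $\rho_s\geq c$ and $|\nabla^k(\rho_s-1)|\leq C_kN^{-k/2}e^{-cs/N}$. So $\Phi_s$ converges to a diffeomorphism $T^x$, smooth in $x$, which takes $\rho_\sigma dy$ to $dy$. Let $P_s(y)$ be the norm of the derivative of $T^x\circ\Phi_s^{-1}$ at $\Phi_s(y)$. By \eqref{eq:harnack},
\begin{equation}\label{eq:crude}
P_s\leq C\big(1+\sqrt{N/s}\big).
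\end{equation}
For a tangent vector $v\in T_xX_N$ we define a vector field $U^\sigma[x,v]$ by
\[U^\sigma[x,v]\circ T^x=\partial_vT^x+DT^x\cdot\sum_{a\in A}w_av_a\Big|_{s=\sigma}.\]

\subsubsection{Inflating a braid}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
\[\hat\rho^x=\eta+c_\sigma\sum_{a\in A}\chi(\sigma^{-1/4}|y-x_a|)\,m_a\big|_{s=\sigma},\]
where the constant $c_\sigma$ makes the mean equal to $1$. For fixed $N$, the difference $\hat\rho^x-\rho_\sigma$ is $O(\exp(-\sigma^{-1/2}/10))$ in every $C^k$-norm in $(x,y)$. Both densities are at least $\eta$, and their derivatives are bounded by powers of $1/\sigma$.

Let $Q^x$ be Moser's diffeomorphism \cite{Mo} taking $\hat\rho^xdy$ to $\rho_\sigma dy$, that is, the time-one map of the field $\nabla\Delta^{-1}(\hat\rho^x-\rho_\sigma)/((1-\tau)\hat\rho^x+\tau\rho_\sigma)$. By the bounds above it is $O(\eta)$-close to the identity in the $C^1$-norm in $(x,y)$. The map $I^x=T^xQ^x$ takes $\hat\rho^xdy$ to $dy$.

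Let $\mathbf c(t)=(x_a(t))$ be a braid, and let $r$ be less than a third of the least distance between its lifted points. Cut off the linear Hamiltonian of the constant field $\dot x_a$, normalized to vanish at $x_a$, by $\chi(|y-x_a|/r)$. Summing over $a$ gives an area-preserving isotopy $F^{\mathbf c}_t$ that translates the discs of radius $r/2$ along the strands. For $\sigma^{1/4}<r/2$ it takes $\hat\rho^{\mathbf c(0)}dy$ to $\hat\rho^{\mathbf c(t)}dy$. Therefore
\[\Psi^\sigma_t(\mathbf c)=I^{\mathbf c(t)}\circ F^{\mathbf c}_t\circ(I^{\mathbf c(0)})^{-1}\]
is an isotopy in $\G$ starting at $\id$. We call it the \emph{inflation} of $\mathbf c$.

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $1<p\leq2$, and let $\Pi$ be a generalized braid for $\phi\in\G$, with mean velocity $\bar u$. There are smooth isotopies in $\G$ from $\id$ to $\phi$ whose generating fields $U^k$ satisfy
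\[\limsup_{k\to\infty}\int_0^1\|U^k_t-\bar u_t\|_p\,dt\leq C\int_0^1\|\dot\gamma(t)-\bar u_t(\gamma(t))\|_{L^p(\Pi)}\,dt,\]
where $C$ depends only on $p$. In particular $d_p(\id,\phi)\leq(1+2C)\,l_p(\Pi)$. If $\Pi$ has a velocity field, then $U^k\to\bar u$ in $L^1([0,1],L^p)$ and $d_p(\id,\phi)\leq l_p(\Pi)$.
\end{thm}

This compares the distance with Shnirelman's relaxed problem.

\begin{cor}\label{cor:min}
The least length $m_p(\phi)$ of a generalized braid for $\phi$ is attained, and
\[m_p(\phi)\leq d_p(\id,\phi)\leq C\,m_p(\phi).\]
If some minimizer has a velocity field, then $d_p(\id,\phi)=m_p(\phi)$.
\end{cor}

The same comparison can be stated with finite braids alone. Call a braid \emph{$\delta$-equidistributed} if at every time the empirical measure of its points is within Wasserstein distance $\delta$ of $\mu$. Let $b_p(\phi,\delta)$ be the infimum of the lengths of $\delta$-equidistributed braids, on any number of strands, that follow some isotopy in $\G$ from $\id$ to $\phi$. The following is the converse of the lower bounds by braids.

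\begin{cor}\label{cor:finite}
The limit $b_p(\phi)=\lim_{\delta\to0}b_p(\phi,\delta)$ satisfies $b_p(\phi)\leq d_p(\id,\phi)\leq C\,b_p(\phi)$.
\end{cor}

The next statement has no constant in it: the distance does not change if one admits flows that are merely continuous.

\begin{cor}\label{cor:homeo}
Let $\{h_t\}$ be a continuous isotopy of area-preserving homeomorphisms from $\id$ to $\phi\in\G$, almost all of whose trajectories are absolutely continuous. Then $d_p(\id,\phi)\leq\int_0^1\|\partial_th_t\|_p\,dt$.
\end{cor}

Finally, the $L^p$-norm is not $C^0$-continuous, but it cannot drop by more than a fixed factor under $C^0$-small perturbations.

\begin{cor}\label{cor:C0}
If $\phi_k,\phi\in\G$ and $\phi_k\to\phi$ uniformly, then $d_p(\id,\phi)\leq C\liminf_kd_p(\id,\phi_k)$.
\end{cor}

\subsection{Outline of the proof}

Theorem \ref{thm:main} follows from two propositions. The first is topological. It says that in the limit $\sigma\to0$ the endpoint of the inflation depends only on the homotopy class of the braid.

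\begin{prop}\label{prop:top}
Let $\mathbf c,\mathbf c'$ be braids that are homotopic with fixed endpoints. If $r$ is small enough, then as $\sigma\to0$:
\begin{enumerate}
\item[(i)] the field generating $\Psi^\sigma_t(\mathbf c)$ differs from $U^\sigma[\mathbf c(t),\dot{\mathbf c}(t)]$ by $o(1)$ in $L^1([0,1],L^p)$;
\item[(ii)] $d_p(\Psi^\sigma_1(\mathbf c),\Psi^\sigma_1(\mathbf c'))\to0$.
\end{enumerate}
\end{prop}

The second is analytic, and estimates the velocity of the inflation of a random braid.

\begin{prop}\label{prop:an}
Let $\Pi$ be a generalized braid, and let $\mathbf c$ consist of $N$ independent paths with law $\Pi$. There is a random braid $\til{\mathbf c}$, homotopic to $\mathbf c$ with fixed endpoints, such that for every smooth divergence-free field $u_t$ and all $\sigma<\sigma(N)$,
\[\E\int_0^1\big\|U^\sigma[\til{\mathbf c}(t),\dot{\til{\mathbf c}}(t)]-u_t\big\|_p\,dt\leq C\int_0^1\|\dot\gamma(t)-u_t(\gamma(t))\|_{L^p(\Pi)}\,dt+o(1).\]
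The term $o(1)$ is independent of $\sigma$ and tends to zero as $N\to\infty$.
\end{prop}

For $p<2$ we shall take $\til{\mathbf c}=\mathbf c$. For $p=2$ this does not work: two strands passing at distance $d$ turn their cells at a rate of order $1/d$, which just fails to be square-integrable in the plane. The following lemma shows that this rate becomes square-integrable once a bounded delay in the angle is allowed.

Let $\gamma,\gamma'$ be lifts to $\R^2$ of two independent paths of a generalized braid, in the original scale. For $k\in\Z^2$ put $z_k=\gamma-\gamma'+k$, and let $\theta_k$ be a continuous branch of $\arg z_k$. Partition $[0,1]$ into the maximal dyadic intervals on which $\osc\theta_k\leq3\pi$. Let $\til\theta_k$ interpolate $\theta_k$ linearly on each of them. Then $|\til\theta_k-\theta_k|\leq3\pi$, and the two functions agree at $t=0$ and $t=1$.

\begin{lma}\label{lma:wind}
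Let $p=2$ and put $\vartheta_\eps(t)^2=\E\sum_k|\til\theta_k'(t)|^2\,\id_{\{|z_k(t)|<\eps\}}$. Then $\int_0^1\vartheta_\eps^2\,dt\to0$ as $\eps\to0$.
\end{lma}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\{\phi_t\}$ be the isotopy that $\Pi$ follows, and let $u^\phi$ be its field. Let $u$ be a smooth divergence-free field close to $\bar u$ in $L^1([0,1],L^p)$. Sample $\mathbf c$ from $\Pi$, and let $\mathbf c'$ be the trajectory of $\mathbf c(0)$ under $\{\phi_t\}$. Then $\mathbf c'$ is a sample from the generalized braid of $\{\phi_t\}$, and $\til{\mathbf c}$ and $\til{\mathbf c}'$ are almost surely homotopic. Put
\[\mathcal E_\sigma=\int_0^1\|U^\sigma[\til{\mathbf c},\dot{\til{\mathbf c}}]-u_t\|_p\,dt+C_\phi\int_0^1\|U^\sigma[\til{\mathbf c}',\dot{\til{\mathbf c}}']-u^\phi_t\|_p\,dt.\]
Apply Proposition \ref{prop:an} to both terms and use Fatou's lemma. We find a sample for which
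\[\liminf_{\sigma\to0}\mathcal E_\sigma\leq C\int_0^1\|\dot\gamma-u_t(\gamma)\|_{L^p(\Pi)}\,dt+o(1)\qquad(N\to\infty).\]
Let $U$ generate $\Psi^\sigma_t(\til{\mathbf c})$. By Proposition \ref{prop:top} and \eqref{eq:compare},
\[\int_0^1\|U_t-u_t\|_p\,dt+d_p(\Psi^\sigma_1(\til{\mathbf c}),\phi)\leq\mathcal E_\sigma+o(1)\qquad(\sigma\to0).\]
Run this isotopy on $[0,1-\tau]$, and use $[1-\tau,1]$ for an almost shortest path from its endpoint to $\phi$. For small $\tau$, the resulting field is within $\mathcal E_\sigma+o(1)$ of $u$ in $L^1([0,1],L^p)$. It remains to smooth the isotopy in time, and to let $N\to\infty$ and then $u\to\bar u$. The last assertions follow because $\|\bar u_t\|_p\leq\|\dot\gamma(t)\|_{L^p(\Pi)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}]
In this proof constants may depend on $N$, $r$ and the braids. By \eqref{eq:crude}, $DT^x$ and $DI^x$ are $O(\sigma^{-1/2})$.

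(i) Let $Y$ generate $F^{\mathbf c}_t$, and put $v=\dot{\mathbf c}(t)$ and $v_0=0$. By the chain rule and the bound on $Q^x$, the difference of the two fields at the point $T^x(y)$ is
\[DT^x(y)\Big(\sum_{a\in A\cup\{0\}}w_a(y)\,(Y(y)-v_a)+O(\eta)|v|\Big).\]
We have $Y=v_a$ within distance $r/2$ of $x_a$, and $|Y|\leq C|v|$ everywhere. The total mass of $m_0$, together with the parts of the $m_a$ outside these discs, is $O(\eta)$. Hence the $L^p$-norm of the difference is $O(\sigma^{-1/2}\eta^{1/p})|v|$.

(ii) Join $\mathbf c$ to $\mathbf c'$ by a homotopy $\mathbf c^\tau$ through braids that is piecewise affine in $\tau$. Choose $r$ suitable for all $\mathbf c^\tau$. Then $R_\tau=F_1^{\mathbf c^\tau}(F_1^{\mathbf c})^{-1}$ is a piecewise smooth area-preserving isotopy. It does not depend on $\sigma$, and it fixes pointwise the discs of radius $r/2$ around the points of $x=\mathbf c(1)$. So it preserves $\hat\rho^xdy$, and its field is supported where $\hat\rho^x=\eta$. The path $I^xR_\tau(I^x)^{-1}\Psi^\sigma_1(\mathbf c)$ lies in $\G$, joins $\Psi_1^\sigma(\mathbf c)$ to $\Psi^\sigma_1(\mathbf c')$, and has length $O(\sigma^{-1/2}\eta^{1/p})$.
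\end{proof}

\begin{proof}[Proof of Lemma \ref{lma:wind}]
For an interval $I=[a,b]$ with midpoint $m_I$, put
\[\Delta_I(z)=\big|z(m_I)-\tfrac12(z(a)+z(b))\big|.\]
We need a deterministic fact.

\begin{lma}\label{lma:dyadic}
Let $z:J\to\C\setminus\{0\}$ be continuous. Suppose that $\Delta_I(z)\leq c_j|z(m_I)|$, with $c_j=10^{-3}2^{-j/4}$, for every $j\geq0$ and every dyadic subinterval $I$ of $J$ of length $2^{-j}|J|$. Then $\osc_J\arg z\leq3\pi$.
\end{lma}

\begin{proof}[Proof of Lemma \ref{lma:dyadic}]
Note that $\sum c_j<1/100$. Call $I=[a,b]$ \emph{far} if $|z(b)-z(a)|\leq|z(m_I)|/2$. All small intervals are far, so the maximal far dyadic intervals form a finite partition of $J$. Let $\ell$ be the polygonal path interpolating $z$ on this partition.

Let $I$ be far and put $R=\max_I|z|$. Summing the successive midpoint corrections shows that $z|_I$ is within $R/100$ of its chord. Hence $|z-z(m_I)|\leq|z(m_I)|/4+R/50$ on $I$. This gives $R\leq1.3\,|z(m_I)|$, so the arc and its chord lie in the disc of radius $|z(m_I)|/2$ around $z(m_I)$. Therefore $\ell$ avoids $0$, and a continuous branch of $\arg\ell$ stays within $\pi/3$ of $\arg z$. If $J$ itself is far, we are done.

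If $I$ has length $2^{-j}|J|$ and is not far, then $\Delta_I(z)\leq2c_j|z(b)-z(a)|$. So the chords of its two halves make an angle at most $8c_j$ with its own chord. It follows that every edge of $\ell$ makes an acute angle with the chord of $J$. Thus $\ell$ meets the line through $0$ orthogonal to that chord at most once, and $\osc\arg\ell\leq2\pi$.
\end{proof}

If the partition defining $\til\theta_k$ is trivial, then $|\til\theta_k'|\leq3\pi$. At each time at most one $k$ has $|z_k|<1/2$, so these indices contribute a bounded amount to $\vartheta_{1/2}^2$. Otherwise each interval of the partition has a parent on which $\osc\theta_k>3\pi$, and
\[\int_0^1|\til\theta_k'|^2dt\leq36\pi^2\sum_{J\text{ dyadic}}|J|^{-1}\id_{\{\osc_J\theta_k>3\pi\}}.\]
If $\osc_J\theta_k>3\pi$, then by Lemma \ref{lma:dyadic} there is a dyadic $I\subset J$, of length $2^{-j}|J|$, with
\[|z_k(m_I)|<2c_j^{-1}\max(\Delta_I(\gamma),\Delta_I(\gamma')).\]
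Given $\gamma$, the point $\gamma'(m_I)$ is uniformly distributed on $T^2$. So the expected number of $k$ with $|z_k(m_I)|<R$ is $\pi R^2$, even if $R$ depends on $\gamma$. The same holds with $\gamma$ and $\gamma'$ exchanged. Consequently
\[\E\sum_k\sum_J|J|^{-1}\id_{\{\osc_J\theta_k>3\pi\}}\leq C\sum_{j\geq0}2^{-j}2^{j/2}\;\E\sum_{I\text{ dyadic}}\frac{\Delta_I(\gamma)^2}{|I|}\leq C\,\E\int_0^1|\dot\gamma|^2dt.\]
The last step is Bessel's inequality for the Haar system. Thus $\int\vartheta_{1/2}^2dt<\infty$. Almost surely no $z_k$ vanishes, so dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:an}]
We work on $\T$. Let $x_a,v_a$ be the positions and velocities of the lifted strands of $\mathbf c$. Put $d_{ab}=|x_a-x_b|$ and $x_{ab}=(x_a+x_b)/2$.

\medskip
\textbf{Step 1: slowing down close pairs.} If $p<2$, put $\chi_{ab}=0$ and $\vartheta_\eps=0$. If $p=2$, put
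\[\chi_{ab}=\chi(d_{ab})\prod_{e\neq a,b}\Big(1-\chi\Big(\frac{|x_e-x_{ab}|}{10\,d_{ab}}\Big)\Big).\]
Call $a,b$ \emph{partners} if $\chi_{ab}>0$. In that case $d_{ab}<1$, and every other point is farther than $5d_{ab}$ from $x_{ab}$. So each point has at most one partner, and the discs having the partner pairs as diameters are disjoint and contain no other points. Call $a,b$ \emph{isolated} if $p=2$, $d_{ab}\leq1/2$, and no other point is within $10d_{ab}$ of $x_{ab}$. In that case $\chi_{ab}=1$ and $\dot\chi_{ab}=0$.

Let $\theta_{ab},\til\theta_{ab}$ be the angles of Lemma \ref{lma:wind} for the pair $a,b$. Define $\til{\mathbf c}$ by rotating each pair of partners about its midpoint through the angle $\chi_{ab}(\til\theta_{ab}-\theta_{ab})$. These angles vanish at the initial and final times. Scaling them to zero is a homotopy to $\mathbf c$.

Let $\til x_a,\til v_a$ be the new positions and velocities. We have $|\til x_a-x_a|\leq1$. If $a$ has partner $b$, then $d_{ab}\leq d_{ae}/4$ for all other $e$. Hence $\frac12d_{ae}\leq|\til x_a-\til x_e|\leq2d_{ae}$ for all $a,e$.

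For partners put $\Theta_a=\chi_{ab}\,\partial_t\til\theta_{ab}$ and $o_a=x_{ab}$. Then $\til v_a=v_a'+i\Theta_a(\til x_a-o_a)$, where
\[v'_a=\frac{v_a+v_b}2+\Big(\frac{\dot d_{ab}}{d_{ab}}+i(1-\chi_{ab})\dot\theta_{ab}+i\dot\chi_{ab}(\til\theta_{ab}-\theta_{ab})\Big)(\til x_a-o_a).\]
For a point without a partner put $\Theta_a=0$, $o_a=x_a$ and $v_a'=v_a$. We record two consequences of this formula:
\begin{equation}\label{eq:pair}
\til v_a+\til v_b=v_a+v_b\ \text{ for partners},\qquad v'_a-v'_b\parallel\til x_a-\til x_b\ \text{ for isolated pairs}.
\end{equation}
Differentiating $\chi_{ab}$ also gives
\begin{equation}\label{eq:spread}
|v'_a-v_a|\leq C\sum_{e:\,d_{ae}\leq11}|v_e-v_a|.
\end{equation}

From now on we fix a time at which the velocities are in $L^p$ and $\bar u$ is divergence-free. Then the pairs $(x_j,v_j)$, $1\leq j\leq N$, are independent and identically distributed, $x_j$ is uniform, and $\E\,\nabla f(x_j)\cdot v_j=0$ for all $f\in C^\infty(\T)$. Let $\|u\|$ denote the $C^1$-norm of $u$ on $T^2$. Put
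\[\lambda=\eps\|u\|,\qquad f_a=|v_a-u(x_a)|+\lambda,\qquad\kappa=(\E f_1^p)^{1/p}+\vartheta_\eps,\qquad\beta=1-\tfrac1p.\]
The Lipschitz constant of $u$ on $\T$ is at most $\lambda$. We shall prove that $U=U^\sigma[\til x,\til v]$ satisfies
\begin{equation}\label{eq:goal}
\E\|U-u\|_p\leq C(\kappa+\eps^\beta\|u\|)\qquad\text{for }\sigma<\sigma(N).
\end{equation}
Integrating over time and applying Lemma \ref{lma:wind} then gives the proposition. In what follows, $m_a,w_a,\rho,W,\Phi$ and $P$ are built from the configuration $\til x$.

\medskip
\textbf{Step 2: the environment of a point.} Put $Z_s=\sum_{k=0}^2s^{k/2}|\nabla^k(\rho_s-1)|$.

\begin{lma}\label{lma:env}
There are random variables $\Gamma_a\geq1$ that depend only on the positions $x_j$, are invariant under a common translation of them, and satisfy
\[Z_s(y)\leq\Gamma_as^{-1/4}\Big(1+\frac{|y-x_a|}s\Big)\quad(1\leq s\leq N),\qquad\#\{e:d_{ae}\leq R\}\leq C\Gamma_aR^2\quad(R\geq1).\]
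Conditionally on the strand of $a$ and on at most two other strands, each moment of $\Gamma_a$ is bounded by a constant. Moreover $\E Z_s(y)^q\leq C_qs^{-q/2}$ for $1\leq s\leq N$.
\end{lma}

\begin{proof}[Proof of Lemma \ref{lma:env}]
Put $\rho^0_s=\sum_ag_s(\cdot-x_a)$. Rosenthal's inequality \cite{Ro} states that for independent centered variables and $q\geq2$,
\[\E\Big|\sum\xi_j\Big|^q\leq C_q\Big(\sum\E|\xi_j|^q+\big(\sum\E\xi_j^2\big)^{q/2}\Big).\]
It gives $\E|\rho^0_s(y)-1|^q\leq C_qs^{-q/2}$ for $\frac12\leq s\leq N$. Fixing three strands changes $\rho^0_s$ by $O(1/s)$, so the same bound holds conditionally.

Let $Z^*_s(y)$ be the supremum of $Z_s(y)$ over all $\sigma$ and all periodic configurations $\til x$ with $|\til x_e-x_e|\leq1$. For $s\geq1$, such a displacement changes $Z_s$ by at most $Cs^{-1/2}\rho^0_{2s}$. Let $s'\geq1$ be dyadic. By the semigroup property, on the box $s'\leq s\leq2s'$, $|y-y'|\leq\sqrt{s'}$ we have
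\[Z^*_s(y)\leq C\big(g_{8s'}*|\rho^0_{s'/2}-1|\big)(y')+C/\sqrt{s'}.\]
So the supremum of $Z^*$ over the box has $L^q$-norm at most $C_q/\sqrt{s'}$. Define
\[\Gamma_a=1+\sup_{1\leq s\leq N,\ y\in\R^2}\frac{s^{1/4}Z_s^*(y)}{1+|y-x_a|/s}.\]
Summing $q$-th moments over a covering by boxes bounds the conditional expectation of $\Gamma_a^q$ by $C_q\sum_{s'}(s')^{1-q/4}$, which is finite for $q>4$. Finally, the number of points within distance $R$ of $x_a$ is at most $CR^2\rho^0_{R^2}(x_a)$ if $R^2\leq N$, and at most $CR^2$ otherwise.
\end{proof}

Put $h_a=\Gamma_a\sum_{e:\,d_{ae}\leq11}f_e$. By \eqref{eq:spread},
\begin{equation}\label{eq:h}
\lambda+|v_a-u(x_a)|+|v'_a-u(x_a)|\leq Ch_a.
\end{equation}
If $n\geq0$ is a translation-invariant function of the positions, its conditional expectation given any one strand is constant. Hence $\E[f_j^pn]=\E f_j^p\cdot\E n$. Together with the count in Lemma \ref{lma:env}, this gives
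\begin{equation}\label{eq:hom}
\E[\Gamma_1^Ch_1^p\,n]\leq C\kappa^p\,\E[\Gamma_1^{C'}n].
\end{equation}
Next, in terms of derivatives with respect to the original time,
\begin{equation}\label{eq:theta}
\Theta_1^2\leq\eps^2\sum_b|\til\theta_{1b}'|^2\,\id_{\{d_{1b}<1\}}.
\end{equation}
Each summand depends on two strands only, and $N\eps^2=1$. Conditioning on these two strands gives $\E[\Gamma_1^C\Theta_1^2]\leq C\vartheta_\eps^2$. Therefore
\begin{equation}\label{eq:kappa}
\E\big[\Gamma_1^C(h_1+|\Theta_1|)^p\big]\leq C\kappa^p.
\end{equation}

\medskip
\textbf{Step 3: trajectories of the heat flow.} Write $y_s=\Phi_s(y)$. We give the set of trajectories in $\R^2$ the measure $d\mathbf m=\rho_\sigma(y)\,dy$, so that $y_s$ has density $\rho_s$. Put
\[L_a=1+|y-\til x_a|^2/s,\qquad L_0=1,\qquad\bar L=\sum_aw_aL_a.\]
Then $|W_a|\leq\sqrt{L_a/s}$ and $|W|\leq\sqrt{\bar L/s}$. Functions of $(s,y)$ are always evaluated at $(s,y_s)$. For $a\in A$ and $\sigma\leq s\leq N$ define
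\[D=\sup_{s\leq s'\leq N}\frac{|y_{s'}-x_a|}{1+s'},\qquad M_a=\Gamma_a(1+D)+L_a+\bar L.\]

\begin{lma}\label{lma:traj}
For every $a\in A$ we have $P_s\leq C(1+s^{-1/2})M_a^C$. If $s\geq1$, then $Z_s\leq2M_as^{-1/4}$. For every $q$,
\[\int w_aM_a^q\,d\mathbf m\leq C(1+s)\,\Gamma_a^C.\]
\end{lma}

\begin{proof}[Proof of Lemma \ref{lma:traj}]
By Lemma \ref{lma:env}, $Z_{s'}\leq2M_a(s')^{-1/4}$ for $\max(s,1)\leq s'\leq N$. Where $Z\leq\frac12$ we have $|\nabla W|\leq CZ/s'$. Together with \eqref{eq:harnack}, this bounds the largest eigenvalue of $\nabla W$ by $C\min(1,Z)/s'$. The integral of this bound over $[\max(s,1),N]$ is at most $C+C\log M_a$. Using \eqref{eq:harnack} below time $1$, and the exponential decay after time $N$, we obtain the estimate on $P_s$.

Let $d\nu=w_a(s,y_s)\,d\mathbf m$. This measure has mass at most $1$, it is dominated by $\mathbf m$, and all moments of $L_a(s,y_s)$ under it are bounded. Fix $q\geq6$, and put $\omega_{s'}(y)=(1+|y-x_a|/(1+s'))^{-3}$. By Jensen's inequality and the count in Lemma \ref{lma:env},
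\[\int\omega_{s'}\bar L^q\,d\nu\leq\int\omega_{s'}\Big(\eta+\sum_{e\in A}m_eL_e^q\Big)dy\leq C(1+s')^2+C\sum_{e\in A}\omega_{s'}(x_e)\leq C\Gamma_a(1+s')^2,\]
where the integrands are taken at time $s'$. Put $k_{s'}=\omega_{s'}^{1/q}\bar L$ at that time. Then $\|k_{s'}\|_{L^q(\nu)}\leq C\Gamma_a(1+s')^{1/3}$, and $\bar L\leq k_{s'}(1+D)^{1/2}$. Integrating $|W|\leq\bar L/\sqrt{s'}$ gives
\[D\leq1+\sqrt{L_a}+(1+D)^{1/2}H,\qquad H=\int_s^N\frac{k_{s'}\,ds'}{\sqrt{s'}\,(1+s')}.\]
Hence $1+D\leq4+2\sqrt{L_a}+H^2$. By Minkowski's inequality, $\|H\|_{L^q(\nu)}\leq C\Gamma_a$. This bounds $\int(1+D)^{q/2}d\nu$ by $C\Gamma_a^C$. By the Cauchy--Schwarz inequality, $\int\bar L^{q/2}d\nu\leq C(1+s)\Gamma_a^C$ at time $s$. Since $q$ is arbitrary, the lemma follows.
\end{proof}

For a periodic function $F$ of the trajectory, put $\nm F=(\E\,N^{-1}\int_\T|F|^pd\mathbf m)^{1/p}$. A sum over $a\in A$ integrated over $\T$ unfolds to a sum over the $N$ strands integrated over $\R^2$. Thus Jensen's inequality, Lemma \ref{lma:traj} and \eqref{eq:kappa} give
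\begin{equation}\label{eq:basic}
\Big[\!\!\Big[\sum_{a\in A}w_aM_a^C(h_a+|\Theta_a|)\Big]\!\!\Big]\leq C(1+s)\,\kappa.
\end{equation}

\medskip
\textbf{Step 4: the variation of a trajectory.} Let $\partial_t$ denote the derivative with respect to the configuration in the direction $\til v$. Let $\xi_s$ solve
\[\partial_s\xi=\nabla W\,\xi+\partial_tW,\qquad\xi_\sigma=\sum_{a\in A}w_a\til v_a.\]
Then $\xi_\infty=U\circ T^{\til x}$. For any family of vector fields $V_s$,
\[\frac d{ds}(\xi-V)=\nabla W\,(\xi-V)+\Omega,\qquad\Omega=\partial_tW-\partial_sV+\nabla_VW-\nabla_WV.\]
For $s>1$ we take $V=u$. For $s\leq1$ we take
\[V=\sum_aw_aY_a,\qquad Y_a(y)=v'_a+i\Theta_a(y-o_a),\qquad Y_0=0.\]
Here $Y_a$ is an infinitesimal isometry, and $Y_a(\til x_a)=\til v_a$. By Duhamel's formula,
\begin{equation}\label{eq:duh}
|U-u|\circ T^{\til x}\leq P_\sigma|\xi_\sigma-V_\sigma|+P_1|V_1-u|+\int_\sigma^\infty P_s|\Omega_s|\,ds.
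\end{equation}
We choose $\sigma(N)$ so that $\sqrt N\,\sigma^{-1/2}\eta^{1/8}\leq\eps$ for $\sigma<\sigma(N)$.

We have $|\xi_\sigma-V_\sigma|\leq\sqrt\sigma\sum_aw_a|\Theta_a|\sqrt{L_a}$. By \eqref{eq:h} we also have
\[|V_1-u|\leq C\sum_{a\in A}w_a\sqrt{L_a}\,(h_a+|\Theta_a|)+w_0\|u\|.\]
The term with $w_0$ contributes at most $C\sqrt N\eta^{1/p}\|u\|\leq C\lambda$, by \eqref{eq:crude}. So by Lemma \ref{lma:traj} and \eqref{eq:basic}, the first two terms of \eqref{eq:duh} have $\nm{\,\cdot\,}\leq C\kappa$. It remains to estimate the integral.

\medskip
\textbf{Step 5: small scales, $\sigma\leq s\leq1$.} Each component satisfies the two continuity equations
\[\partial_tm_a+\dv(m_aY_a)=0,\qquad\partial_sm_a+\dv(m_aW_a)=0.\]
Hence so does the triple $(\rho,V,W)$. With the convention $\dv(X\otimes X')=(\dv X)X'+\nabla_XX'$, it follows that
\[\rho\,\Omega=\partial_t(\rho W)-\partial_s(\rho V)+\dv\big(\rho\,(V\otimes W-W\otimes V)\big).\]
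The same identity holds for each triple $(m_a,Y_a,W_a)$. For these the left side vanishes, because $\partial_tW_a+\nabla_{Y_a}W_a-\nabla_{W_a}Y_a=0$. Subtracting the sum of the component identities removes the $t$- and $s$-derivatives, and leaves
\[\rho\,|\Omega|=\frac12\Big|\nabla\sum_{a,b\in A\cup\{0\}}\rho\,w_aw_b\,q_{ab}\Big|,\qquad q_{ab}=\det(Y_a-Y_b,\,W_a-W_b).\]
Note that $|\nabla\log(\rho w_aw_b)|=2|W-W_a-W_b|\leq C\sqrt{(L_a+L_b+\bar L)/s}$.

Let $a,b\in A$. Then $W_a-W_b=(\til x_b-\til x_a)/2s$, and $d_{ab}\leq C\sqrt{s(L_a+L_b)}$. For partners we have $Y_a-Y_b=v'_a-v'_b$. So $q_{ab}=0$ for isolated pairs, by \eqref{eq:pair}. If $a,b$ are not partners, then $|y-o_a|\leq\sqrt{sL_a}+d_{ab}$. In all cases \eqref{eq:h} gives
\[|q_{ab}|+\sqrt s\,|\nabla q_{ab}|\leq C(L_a+L_b)^{3/2}(K_{ab}+K_{ba}),\]
where
\[K_{ab}=s^{-1/2}h_a\id_{\{a,b\text{ not isolated}\}}+|\Theta_a|\id_{\{a,b\text{ not partners}\}}.\]
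The same bound holds for $b=0$, with $K_{a0}=s^{-1/2}(h_a+|\Theta_a|+\|u\|)$ and $K_{0a}=0$. Put $d_{a0}=0$. By symmetry and Lemma \ref{lma:traj},
\[sP_s|\Omega_s|\leq C\sum_{a\in A}\sum_{b\neq a}w_aw_b\,M_a^C\,(1+d_{ab}^2/s)^2K_{ab}.\]

We raise this to the power $p$, using Jensen's inequality for the weights $w_aw_b$. Since $\rho w_aw_b\leq\sqrt{m_am_b}$, the Cauchy--Schwarz inequality and Lemma \ref{lma:traj} give
\[\int w_aw_bM_a^C\,d\mathbf m\leq C\Gamma_a^C\Big(\int\sqrt{m_am_b}\,dy\Big)^{1/2}.\]
The last integral is at most $e^{-d_{ab}^2/32s}$ for $b\in A$, and at most $C\sqrt\eta$ for $b=0$. By the choice of $\sigma(N)$, the terms with $b=0$ contribute at most $C\kappa$ to $\int_\sigma^1\nm{P_s\Omega_s}\,ds$. The other terms contribute to $\nm{sP_s\Omega_s}^p$ at most
\[C\,\E\big[\Gamma_1^C\,(s^{-p/2}h_1^p\,n+|\Theta_1|^p\,n')\big].\]
Here $n$ is the sum of $e^{-d_{1b}^2/100s}$ over those $b\neq1$ for which $1,b$ are not isolated. Similarly, $n'$ is the sum over those $b\neq1$ that are not the partner of $1$.

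To estimate these expectations, we condition on the strands involved and apply Lemma \ref{lma:env}. Two different lifts of one strand are at distance at least $\sqrt N$, so the terms involving both contribute $O(e^{-c/s})$.

If $p<2$, then $\E[\Gamma_1^Cn]\leq Cs$ and $\Theta_1=0$. If $p=2$, a pair that is not isolated either has $d_{1b}>1/2$ or has a third point within distance $11d_{1b}$ of $x_1$. Thus
\[\E[\Gamma_1^Cn]\leq Ce^{-c/s}+C\int_{\R^2}|z|^2e^{-|z|^2/100s}\,dz\leq Cs^2.\]
Also, by \eqref{eq:theta}, conditioning on the two strands of each summand and on the third strand appearing in $n'$ gives $\E[\Gamma_1^C\Theta_1^2n']\leq Cs\,\vartheta_\eps^2$. By \eqref{eq:hom}, the contribution above is at most $C\kappa^ps^{1-p/2}$ if $p<2$, and at most $C\kappa^2s$ if $p=2$. In both cases
\[\int_\sigma^1\nm{P_s\Omega_s}\,ds\leq C\kappa.\]

\medskip
\textbf{Step 6: large scales, $s\geq1$.} For $k=1,2$ put
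\[B_k(y)=s^{k/2}\sum_{a\in A}\nabla^km_a(y)\cdot(\til v_a-u(y))=-s^{k/2}(\partial_t+\nabla_u)\nabla^{k-1}\rho.\]
Since $\Omega=(\partial_t+\nabla_u)W-\nabla_Wu$, we have
\begin{equation}\label{eq:large}
s|\Omega|\leq\rho^{-1}\big(|B_2|+\sqrt s\,|W||B_1|\big)+\lambda s|W|.
\end{equation}
We claim that for $1\leq s\leq N$,
\begin{equation}\label{eq:B}
\big(\E\|B_k\|_p^p\big)^{1/p}\leq Cs^{-\beta}(\kappa+\lambda\sqrt s).
\end{equation}

First form $B_k$ with the unmodified data $(x_a,v_a)$. For fixed $y$ it is then a sum of $N$ independent terms. They are centered, because $\bar u$ and the constant field $u(y)$ are divergence-free. The $j$-th term is bounded by $C(f_j+\lambda\sqrt s)$ times the periodization of $g_{2s}(y-x_j)$. The $p$-th power of this periodization has integral at most $Cs^{1-p}$ over $\T$. The inequality $\E|\sum\xi_j|^p\leq2\sum\E|\xi_j|^p$ of von Bahr and Esseen \cite{BE}, valid for independent centered variables and $1\leq p\leq2$, gives \eqref{eq:B} for this sum.

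To pass to $(\til x_a,\til v_a)$, expand $\nabla^kg_s$ around the midpoint of each pair of partners. The leading terms cancel by \eqref{eq:pair}. So the change in $B_k$ is at most
\[Cs^{-1/2}\sum_{a\in A}g_{2s}(y-x_a)\,(h_a+|\Theta_a|+\lambda\sqrt s).\]
By Lemma \ref{lma:env}, $\sum_eg_{2s}(y-x_e)\leq C\Gamma_a(1+|y-x_a|/\sqrt s)^2$. H\"older's inequality and \eqref{eq:kappa} then bound the norm of the change by $Cs^{-1/2}(\kappa+\lambda\sqrt s)$. As $\beta\leq1/2$, the claim follows.

Let $1\leq s\leq N$. Call a trajectory \emph{good} at time $s$ if $P_s\leq s^{\beta/2}$ and $Z_s\leq1/2$. On good trajectories we have $\frac12\leq\rho\leq\frac32$ and $|W|\leq Z/\sqrt s$. Hence \eqref{eq:large}, \eqref{eq:B} and the moment bound on $Z_s$ give
\[\nm{\id_{\rm good}\,sP_s\Omega_s}\leq Cs^{-\beta/2}(\kappa+\lambda\sqrt s).\]
On all trajectories, \eqref{eq:large} and \eqref{eq:h} give
\[sP_s|\Omega_s|\leq C\sqrt s\sum_{a\in A}w_aM_a^C(h_a+|\Theta_a|).\]
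If the trajectory is not good, then $s\leq CM_a^C$ for every $a$, by Lemma \ref{lma:traj}. We may therefore multiply each summand by $(CM_a^C/s)^3$. By \eqref{eq:basic}, these trajectories contribute at most $C\kappa/s$. Altogether,
\[\int_1^N\nm{P_s\Omega_s}\,ds\leq C\big(\kappa+\lambda N^{(1-\beta)/2}\big)=C(\kappa+\eps^\beta\|u\|).\]

Finally let $s\geq N$. Then $P_s\leq C$ and $\rho_s\geq c$. The functions $\rho_s-1$ and $\partial_t\rho_s$ have mean zero, and they are obtained by the heat flow from their values at time $N/2$. Hence
\[\int_N^\infty\sup_\T|\Omega_s|\,ds\leq\frac CN\int_\T\big(|B_1|+\|u\|\,Z\big)\Big|_{s=N/2}\,dy.\]
By \eqref{eq:B} and Lemma \ref{lma:env}, the $L^p$-norm of this random variable is at most $C(\kappa+\eps^\beta\|u\|)$. Inserting all the estimates into \eqref{eq:duh} proves \eqref{eq:goal}.
\end{proof}

\section{Limits of braids and proofs of the corollaries}

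We use two classical facts. The inclusions $T^2\subset\G\subset\Homeo_0(T^2)$, where $T^2$ acts by translations, induce isomorphisms of fundamental groups \cite{EE,Mo,Ha}. The group $\Homeo_0(T^2)$ is locally contractible \cite{HD}.

In particular, isotopies from $\id$ to a given map are classified up to homotopy by their lifts to $\R^2$, and these lifts differ by integer translations. The displacement of a lifted strand is at most its length. So a bound on the length of a braid, or of a generalized braid, leaves only finitely many classes of isotopies that it can follow.

We also note that any measure on paths of finite length $l$ can be reparametrized so that $\|\dot\gamma(t)\|_p$ is almost everywhere at most $l+\delta$, for any given $\delta>0$. This preserves length, incompressibility, equidistribution and braid types.

\begin{lma}\label{lma:limit}
Let $\Pi_k$ be probability measures on absolutely continuous paths in $T^2$, with actions at most $(l+o(1))^p$, whose time-$t$ marginals converge weakly to $\mu$ for every $t$. Let $\{\phi^k_t\}$ be continuous isotopies starting at $\id$ that converge uniformly to a smooth isotopy $\{\phi_t\}$ in $\G$. Suppose that for every $n$, the probability that $n$ independent paths of $\Pi_k$ form a braid following $\{\phi^k_t\}$ tends to $1$. Then there is a generalized braid for $\phi_1$ of length at most $l$.
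\end{lma}

\begin{proof}
Since $p>1$, the action has compact sublevel sets in $C([0,1],T^2)$. So a subsequence of $\Pi_k$ converges weakly to a generalized flow $\Pi$ of action at most $l^p$. By H\"older's inequality, $l_p(\Pi)\leq l$.

Two independent paths of $\Pi$ almost surely do not meet. Indeed, if they meet, then either they start within distance $R$ of each other, or the function $\min(\operatorname{dist}(\gamma,\gamma'),R)$ has variation at least $R$. By incompressibility the expected variation is at most $2\pi R^2l$. So the probability of meeting is at most $\pi R^2+2\pi Rl$, for every $R>0$.

Fix $n$. By Skorokhod's theorem we may assume that the sampled $n$-tuples $\mathbf c^k$ converge uniformly to $\mathbf c$, almost surely. Along a subsequence, almost surely $\mathbf c^k$ follows $\{\phi_t^k\}$ for all large $k$. The contractible loops formed by $\mathbf c^k$ and the reversed trajectory $\phi^k_t(\mathbf c^k(0))$ converge uniformly to the corresponding loop for $\mathbf c$. That loop lies in $X_n$, so it is contractible as well.
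\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
Smooth isotopies are generalized braids, so $m_p\leq d_p$. Take a minimizing sequence, reparametrize it, and pass to a subsequence that follows a single isotopy. Lemma \ref{lma:limit} gives a minimizer. The remaining statements follow from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The trajectories of a fine grid under an almost shortest isotopy show that $b_p(\phi,\delta)\leq d_p(\id,\phi)$. Conversely, choose $\delta_k$-equidistributed braids as in the definition, with $\delta_k\to0$ and with lengths tending to $b_p(\phi)$. Their numbers of strands tend to infinity. After reparametrizing and passing to a subsequence, Lemma \ref{lma:limit} applies to the uniform measures on their strands. Thus $m_p(\phi)\leq b_p(\phi)$, and Corollary \ref{cor:min} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homeo}]
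We may assume that the length is finite and, after reparametrization, that the action is finite. The isotopy $\{h_t\}$ is homotopic, with fixed endpoints, to a smooth isotopy in $\G$. So its trajectories form a generalized braid for $\phi$. This generalized braid has the velocity field $(\partial_th_t)\circ h_t^{-1}$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C0}]
Pass to a subsequence realizing the lower limit $l$, which we may assume finite. Let $\Pi_k$ be the generalized braids of almost shortest isotopies from $\id$ to $\phi_k$, suitably reparametrized. Fix a smooth isotopy $\{\psi_t\}$ in $\G$ from $\id$ to $\phi$. By local contractibility there are continuous isotopies $\{h^k_t\}$ from $\id$ to $\phi_k\phi^{-1}$ that converge uniformly to the constant isotopy.

The isotopy defining $\Pi_k$ is homotopic to $\{h^k_t\psi_t\}$ composed with a loop of translations. The class of this loop is bounded, because the lengths are. Passing to a subsequence and changing $\{\psi_t\}$, we may assume that the class is trivial. Lemma \ref{lma:limit} gives $m_p(\phi)\leq l$, and Corollary \ref{cor:min} finishes the proof.
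\end{proof}

\end{document}
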